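\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amstext, amsbsy, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pee}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Xn}{X^{[n]}}
\newcommand{\Xpn}{X'^{[n]}}
\newcommand{\Wn}{W^{[n]}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Supp}{{\rm Supp}}
\newcommand{\Sym}{{\rm Sym}}

\begin{document}
\title[Split bordisms and integral cohomology rings]
{Split bordisms and integral cohomology rings of Hilbert schemes}
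\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex bordism between two projective surfaces is shown to induce
one between their Hilbert schemes of points, together with the
universal families. This is used to prove that the integral cohomology
ring of the Hilbert scheme, torsion included, is determined by the
cohomology of the surface with cyclic coefficients and the canonical
class, under a condition at the prime $2$. For arbitrary surfaces it
is determined by a single bordism invariant. The same holds for the
Steenrod operations, the $K$-theory and the complex cobordism ring.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective surface, and let $\Xn$ be the
Hilbert scheme of $n$ points on $X$. The rational cohomology of $\Xn$
is well understood. Its additive structure was found by G\"ottsche
\cite{Got}, and was explained by the Heisenberg operators of Nakajima
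and Grojnowski \cite{Nak, Gro}. Building on the work of Lehn
\cite{Leh}, Li, Qin and Wang \cite{LQW} proved that the ring
$H^*(\Xn; \Q)$ depends only on the ring $H^*(X; \Q)$ and the canonical
class $K_X$ (see \cite{LS, CG, LSh} for explicit descriptions). Over
the integers, Qin and Wang \cite{QW} introduced integral operators and
obtained bases of $H^*(\Xn; \Z)/{\rm Tor}$ for a class of surfaces,
which was enlarged in \cite{LQ}. Markman \cite{Ma1} found ring
generators for Poisson surfaces, and Totaro \cite{To2} proved that
$H^*(\Xn; \Z)$ is torsion-free whenever $H^*(X; \Z)$ is. For surfaces
with torsion, the case $n = 2$ was studied in \cite{To1}. We know of no
result for general $n$ on the cup product of such a Hilbert scheme at
the primes $p \le n$. The inductive methods used over $\Q$ lose a
factor of $n!$, and so do not reach these primes.

In this paper we prove the integral form of the theorem of Li, Qin and
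Wang. In the presence of torsion, the ring $H^*(X; \Z)$ has to be
supplemented by its versions with finite coefficients. By the {\it
cohomology system} of $X$ we mean the rings $H^*(X; \Z/m)$ for all
$m \ge 0$, together with the maps induced by homomorphisms of cyclic
groups, the Bocksteins $\beta: H^i(X; \Z/m) \to H^{i+1}(X; \Z)$, and
the Pontryagin squares $H^2(X; \Z/2m) \to H^4(X; \Z/4m)$. Our result
applies to every complex oriented cohomology theory, in particular to
ordinary cohomology with any coefficient ring, to $K$-theory, and to
complex cobordism $MU$.

\begin{theorem} \label{thm_main}
Let $\phi$ be an isomorphism between the cohomology systems of two
surfaces $X$ and $X'$ which preserves the point class and the canonical
class. Assume that $H_1(X; \Z) \otimes \Z_{(2)}$ is a direct sum of
isomorphic cyclic $\Z_{(2)}$-modules. Then for all $n$ and all complex
oriented theories $E$, there are isomorphisms of graded rings
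\begin{eqnarray*}
\Phi_n: \,\, E^*(\Xn) \longrightarrow E^*(\Xpn)
\end{eqnarray*}
with the following properties:
\begin{enumerate}
\item[{\rm (i)}] they commute with integration and with all cohomology
operations, stable or not, between complex oriented theories;

\item[{\rm (ii)}] in $K$-theory, they preserve the class of the tangent
bundle, and satisfy $\Phi_n(v^{[n]}) = \Phi_1(v)^{[n]}$ for every
$v \in K^0(X)$;

\item[{\rm (iii)}] in ordinary cohomology, they intertwine the
Heisenberg operators $\mathfrak a_k(\alpha)$ and
$\mathfrak a_k(\Phi_1(\alpha))$.
\end{enumerate}
On the cohomology systems, $\Phi_1 = \phi$. Without any assumption on
$H_1(X; \Z)$, all these statements hold after inverting $2$.
\end{theorem}

The assumption is satisfied if $H_1(X; \Z)$ has no $2$-torsion, and
also if it is finite with cyclic or elementary Sylow $2$-subgroup. The
isomorphism $\phi$ is not required to come from a map, and nothing is
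assumed about the fundamental groups or the Massey products.

For arbitrary surfaces we use a slightly finer invariant. Given
finitely generated abelian groups $G_1$ and $G_2$, put
\begin{eqnarray} \label{def_T}
T = K(G_1, 1) \times K(G_2, 2).
\end{eqnarray}
A {\it marking} of $X$ is a map $u = (u_1, u_2): X \to T$ such that
$u_{i*}: H_i(X; \Z) \to G_i$ is bijective for $i = 1, 2$. Every surface
has a marking, by the universal coefficient theorem. We call a stably
complex bordism $B$ {\it split} if, for each of its two ends $M$, the
cobordism class of the diagonal extends from $M \times M$ to
$B \times M$.

\begin{theorem} \label{thm_split}
For any two surfaces $X$ and $X'$, the following are equivalent:
\begin{enumerate}
\item[{\rm (a)}] there are markings $u: X \to T$ and $u': X' \to T$
such that $[X, u] = [X', u']$ in $MU_4(T)$;

\item[{\rm (b)}] there is a split bordism between $X$ and $X'$;

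\item[{\rm (c)}] there is a split bordism between $\Xn$ and $\Xpn$ for
every $n \ge 1$.
\end{enumerate}
They imply the existence of ring isomorphisms $\Phi_n$ satisfying
{\rm (i)--(iii)} for all complex oriented theories.
\end{theorem}

The proofs have two main parts. The first is a geometric construction.
Ellingsrud, G\"ottsche and Lehn \cite{EGL} showed, by comparing Chern
numbers, that the complex cobordism class of $\Xn$ depends only on that
of $X$. This was extended in \cite{Gri} to Voisin's Hilbert schemes of
almost complex four-manifolds \cite{Voi}. To compare torsion invariants
we need an actual bordism over which the universal subschemes extend.
A {\it family of length $n$ in a space $W$} is a bundle of
$n$-dimensional commutative algebras together with a continuous map
from its spectrum to $W$ (see Definition~\ref{def_fam}).

\begin{theorem} \label{thm_bord}
Let $W$ be a stably complex bordism between surfaces $X$ and $X'$. For
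every $n \ge 1$, there are a stably complex bordism $\Wn$ between $\Xn$
and $\Xpn$, and a family of length $n$ in $W$ over $\Wn$ which
restricts to the universal families of $X$ and $X'$.
\end{theorem}

We write $W$ as the zero set of a non-holomorphic section of a bundle
over an open subset of $\C^N \times [0,1]$. Such a section cannot be
restricted to a non-reduced subscheme, but it can be approximated by
data which can. These data cut out $\Wn$ in a resolution of the main
component of $(\C^N)^{[n]}$, multiplied by $[0,1]$. In the second part,
we modify $W$ by surgery until all $K$-classes with parameters extend
from $X$ and $X'$ to $W$. The formula of Gholampour and Thomas
\cite{GT} for the diagonal then shows that $\Wn$ is split, and the two
cohomology rings are the same quotient of $E^*(\Wn)$.

Several ingredients have earlier sources. A Chern class formula for the
diagonal is the basic tool of \cite{ES, Ma1, To2}, and Markman
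\cite{Ma2} used it to construct ring isomorphisms in the case of $K3$
surfaces. Holomorphic data varying smoothly over the symmetric product
were introduced in \cite{Voi}. Ohmoto \cite{Ohm} used Hilbert schemes of
higher-dimensional varieties to define operations on algebraic
cobordism. Lemma~\ref{lifting} is an elementary case of the Oka
principle for commutative Banach algebras \cite{Tay}, and the use of
bordism over $T$ is in the spirit of \cite{Kre}.

Our theorems identify the data on which the ring depends. They do not
give closed formulas for its structure constants in the presence of
torsion. We also leave open whether the assumption in
Theorem~\ref{thm_main} is needed for ordinary cohomology.

The paper is arranged as follows. In Sect.~\ref{sect_basics}, we recall
the facts which we need and define tautological classes for topological
bundles. Theorem~\ref{thm_bord} is proved in Sect.~\ref{sect_bord}, and
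split bordisms are studied in Sect.~\ref{sect_split}. In
Sect.~\ref{sect_ring}, we prove Theorems~\ref{thm_main} and
\ref{thm_split}.

\medskip\noindent
{\bf Conventions.} A surface is a connected smooth complex projective
surface. All spaces carry the classical topology, $K$ denotes
topological $K$-theory, and $Y$ denotes a finite CW complex. Complex
oriented theories are multiplicative and commutative. For a closed
stably complex manifold $M$ of even dimension $d$, we write
$\int_M: E^*(M \times Y) \to E^{*-d}(Y)$ for the slant product with the
fundamental class, and $\Delta_M \in E^d(M \times M)$ for the class of
the diagonal. Thus $\int_M \Delta_M \cdot a = a$, where the integral
may be taken over either factor. Pullbacks along projections are often
suppressed.

\section{\bf Basics on Hilbert schemes and tautological classes}
\label{sect_basics}

\subsection{\bf Heisenberg operators and the diagonal}
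\par $\,$

Let $A$ be a smooth quasi-projective variety. The Hilbert--Chow map
$A^{[n]} \to \Sym^n(A)$, $\xi \mapsto [\xi]$, is proper. For an open
subset $\Om \subset A$, let $\Om^{[n]} \subset A^{[n]}$ be the open set
of subschemes supported in $\Om$. A holomorphic bundle $V$ on $\Om$
gives a bundle $V^{[n]}$ on $\Om^{[n]}$ with fibers
$H^0(\xi, V|_\xi)$. In the same way, an algebraic bundle on
$A \times M$ gives one on $A^{[n]} \times M$ for any variety $M$.

For $m \ge 0$ and $k \ge 1$, let
\begin{eqnarray*}
Q_A \,\, \subset \,\, A^{[m+k]} \times A \times A^{[m]}
\end{eqnarray*}
be the closure of the set of triples $(\eta \sqcup \zeta, x, \eta)$,
where $\eta$ is reduced and $\zeta$ is curvilinear of length $k$ and
supported at a point $x \notin \eta$. For a surface $X$, the variety
$Q_X$ is the unique component of maximal dimension of Nakajima's
incidence variety (see \cite{Nak, Leh}). The Heisenberg operators are
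defined, with any coefficient ring, by
\begin{eqnarray}
\mathfrak a_{-k}(\alpha)(a)
 &=& p_{1*}([Q_X] \cdot p_2^*\alpha \cdot p_3^*a), \label{def_a} \\
\mathfrak a_{k}(\alpha)(a)
 &=& (-1)^k p_{3*}([Q_X] \cdot p_2^*\alpha \cdot p_1^*a). \nonumber
\end{eqnarray}

Let $\mathcal I$ be the universal ideal sheaf on $X \times \Xn$. Denote
by $\gamma_n \in K^0(X \times \Xn)$ the class of its derived dual, and
by $\chi_n \in K^0(\Xn)$ the direct image of $\gamma_n$. The following
is due to Gholampour and Thomas.

\begin{theorem} \label{GT}
For every surface $X$, the identity
\begin{eqnarray*}
\Delta_{\Xn} = c_{2n} \big ( \gamma_n^{[n]} - p_2^*\chi_n \big )
\end{eqnarray*}
holds in $H^{4n}(\Xn \times \Xn; \Z)$.
\end{theorem}

Indeed, $\gamma_n^{[n]} - p_2^*\chi_n$ is the class of the shifted
relative Ext complex
$R\mathcal Hom_\pi(\mathcal I_2, \mathcal I_1)[1]$. By Theorem~2 of
\cite{GT}, its Chern class $c_{2n}$ is the image in the integral Chow
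group of the virtual cycle of the nested Hilbert scheme $X^{[n,n]}$.
This scheme is the diagonal, which is smooth of the virtual dimension.

\subsection{\bf Families of finite algebras}
\par $\,$

Let $S$ be a compact metrizable space. Let $\cR$ be a complex vector
bundle of rank $n$ on $S$ whose fibers have continuously varying
structures of commutative unital algebras. Its {\it spectrum}
$\Sp(\cR) \subset \cR^*$ is the set of unital algebra homomorphisms from
the fibers to $\C$. It is closed and bounded, hence compact, and it has
finite fibers over $S$.

A {\it projective $\cR$-module} $\cP$ is the image of an idempotent
matrix of continuous sections of $\cR$. It is a vector bundle on $S$.
By a partition of unity, every locally free $\cR$-module of finite rank
is projective. For $z \in \Sp(\cR)$ lying over $t \in S$, put
$\widehat \cP_z = \cP_t \otimes_{\cR_t, z} \C$. This defines a vector
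bundle $\widehat \cP$ on $\Sp(\cR)$. A section $\sigma$ of $\cP$
induces a section $\widehat \sigma$ of $\widehat \cP$.

\begin{lemma} \label{lifting}
Let $S_0 \subset S$ be closed, and let $Z_0 \subset Z = \Sp(\cR)$ be its
preimage.
\begin{enumerate}
\item[{\rm (i)}] Let $\cP$ be a projective $\cR$-module, $s$ a section
of $\widehat \cP$, and $\delta > 0$. Fix a metric on $\widehat \cP$.
Every section $\sigma_0$ of $\cP|_{S_0}$ with
$|\widehat \sigma_0 - s| < \delta$ on $Z_0$ extends to a section
$\sigma$ of $\cP$ with $|\widehat \sigma - s| < \delta$ on $Z$.

\item[{\rm (ii)}] Let $V$ be a vector bundle on $Z$. Every projective
module $\cP_0$ over $S_0$ with an isomorphism
$\widehat \cP_0 \cong V|_{Z_0}$ extends to a projective module $\cP$
over $S$ with an isomorphism $\widehat \cP \cong V$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Near each $t \in S$ there is a section which satisfies the
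inequality on the fiber $Z_t$. For $t \in S_0$ we take an extension of
$\sigma_0$. For $t \notin S_0$ we use that
$\cP_t \to \bigoplus_{z \in Z_t} \widehat \cP_z$ is onto, by the
Chinese remainder theorem. Since $Z \to S$ is proper, the inequality
persists over a neighborhood of $t$, which we choose disjoint from $S_0$
in the second case. The inequality is a convex condition, so these
sections can be patched by a partition of unity.

(ii) Consider the commutative Banach algebras
$\mathcal A = \Gamma(S, \cR)$ and
\begin{eqnarray*}
\mathcal B = \{ (f, a_0) \in C(Z) \times \Gamma(S_0, \cR) \, | \,
f|_{Z_0} = \widehat a_0 \}.
\end{eqnarray*}
The natural homomorphism $j: \mathcal A \to \mathcal B$ has dense image
by (i). An element of either algebra is invertible exactly when its
image in $C(Z)$ has no zero. Taking determinants, we see that a square
matrix $a$ over $\mathcal A$ has the same spectrum as $j(a)$.

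The restriction $C(Z) \to C(Z_0)$ is surjective. So by Milnor patching
(\S 2 of \cite{Mil}), the given data are induced by a finitely generated
projective $\mathcal B$-module, that is, by an idempotent matrix $e'$
over $\mathcal B$. Choose a matrix $a$ over $\mathcal A$ with $j(a)$
close to $e'$. Its spectrum lies near $\{0, 1\}$, and
\begin{eqnarray*}
e = \frac{1}{2 \pi i} \int_{|\lambda - 1| = 1/2}
(\lambda - a)^{-1} \, d\lambda
\end{eqnarray*}
is an idempotent with $j(e)$ close to $e'$. Close idempotents are
conjugate. Hence the image of $e$ is the required module.
\end{proof}

\begin{definition} \label{def_fam}
A {\it family of length $n$ in a space $W$ over $S$} is a pair
$\cF = (\cR, w)$, where $\cR$ is as above and $w: \Sp(\cR) \to W$ is
continuous. The {\it universal family} of $X$ is the family over $\Xn$
with $\cR = \mathcal O_X^{[n]}$, whose spectrum
$\{ (\xi, x) \, | \, x \in \Supp(\xi) \}$ is mapped to $X$ by the
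projection.
\end{definition}

Let $\cF$ be a family in a compact space $W$, and let $V$ be a vector
bundle on $W \times Y$. The pullback of $\cR$ to $S \times Y$ has
spectrum $\Sp(\cR) \times Y$. By Lemma~\ref{lifting}~(ii), it has a
projective module $\cP$ with $\widehat \cP \cong (w \times 1)^*V$. Let
$V^\cF$ be the vector bundle on $S \times Y$ underlying $\cP$. Its
isomorphism class is independent of the choice of $\cP$, by the same
lemma applied to $S \times Y \times [0,1]$ and the two ends. We obtain
a homomorphism
\begin{eqnarray} \label{taut}
K^0(W \times Y) \to K^0(S \times Y), \qquad v \mapsto v^\cF,
\end{eqnarray}
which is natural in $S$ and $W$. For the universal family of $X$ we
write $v^{[n]}$. If $V$ is algebraic, then the usual tautological bundle
is an admissible choice of $\cP$, so this agrees with the earlier
notation.

\section{\bf Bordisms between Hilbert schemes}
\label{sect_bord}

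\subsection{\bf Equations for a surface in affine space}
\par $\,$

\begin{definition} \label{def_cut}
Let $q: \Om \to M$ be a holomorphic submersion, and let $T_q$ be the
kernel of $dq$. A smooth section $s$ of a complex bundle $P$ on $\Om$
{\it cuts out} $M$ if it has exactly one zero on each fiber of $q$, and
$ds: T_q \to P$ is a complex linear isomorphism at every zero.
\end{definition}

Such a section is transverse to the zero section, and $q$ maps its zero
set diffeomorphically onto $M$. Along the zero set, the real isomorphism
$(dq, ds): T\Om \to TM \oplus P$ is complex linear on $T_q$ and on the
quotient by $T_q$. It is therefore homotopic, through isomorphisms, to a
complex linear one. So the stably complex structure which $M$ inherits
as a zero set is the one given by its complex structure.

We now cut out a surface $X \subset \Pee^{l-1}$ in an open subset of
affine space. Following Jouanolou, let $J$ be the variety of idempotent
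$l \times l$ matrices of rank one whose image is a point of $X$. It is a
closed submanifold of $\C^N$ for every $N \ge l^2$. The projection
$\pi: J \to X$ is a torsor under a holomorphic vector bundle $F$.
Orthogonal projections give a smooth section $\tau$ of $\pi$.

By the theorem of Docquier and Grauert (see Chapter~3 of \cite{For}), a
neighborhood $\Om \subset \C^N$ of $J$ is biholomorphic to a
neighborhood of the zero section in the normal bundle $N_J$. Let
$r: \Om \to J$ be the projection, and $\nu$ the tautological section of
$r^*N_J$. Put
\begin{eqnarray*}
q = \pi \circ r: \Om \to X, \qquad P = r^*N_J \oplus q^*F.
\end{eqnarray*}
The bundle $P$ has rank $N-2$. For a smooth section $\theta$ of $\pi$
over an open set $O \subset X$, define a section of $P$ over
$q^{-1}(O)$ by
\begin{eqnarray} \label{s_theta}
s_\theta(z) = \big ( \nu(z), \,\, r(z) - \theta(q(z)) \big ).
\end{eqnarray}
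It cuts out $O$, its zero set is $\theta(O)$, and it depends affinely on
$\theta$. If $\theta$ is holomorphic, then so is $s_\theta$, and its
zero scheme is the submanifold $\theta(O)$. The global section $s_\tau$
cuts out $X$.

\subsection{\bf Equations for the Hilbert scheme}
\par $\,$

Let $\Om^{[n]}_\circ \subset \Om^{[n]}$ be the open set of those $\xi$
for which $q|_\xi$ is a closed embedding. Sending $\xi$ to $q(\xi)$
defines a map
\begin{eqnarray*}
q^{[n]}: \,\, \Om^{[n]}_\circ \to \Xn.
\end{eqnarray*}
Near the support of such a $\xi$, we may identify $q$ with a projection
$O \times \C^{N-2} \to O$. The subschemes close to $\xi$ are then the
graphs of maps $\xi' \to \C^{N-2}$ with $\xi' \in O^{[n]}$. So
$\Om^{[n]}_\circ$ is locally isomorphic, over $\Xn$, to the total space
of $(\mathcal O_X^{[n]})^{\oplus (N-2)}$. It follows that
$\Om^{[n]}_\circ$ is smooth of dimension $nN$, that the reduced
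subschemes are dense in it, and that $q^{[n]}$ is a submersion with
vertical tangent spaces $H^0(\xi, T_q|_\xi)$.

Fix a metric on $F$ and $\epsilon > 0$. Every finite subset of $X$ has a
neighborhood on which $\pi$ has a holomorphic section within $\epsilon$
of $\tau$. Choose finitely many such sections $\theta_i: O_i \to J$ so
that the sets $\Sym^n(O_i)$ cover $\Sym^n(X)$. Let $\psi_i$ be a
subordinate partition of unity, restricted from smooth functions on a
projective space containing $\Sym^n(X)$. For $c \in \Sym^n(X)$, the
affine combination
\begin{eqnarray*}
\theta_c = \sum_i \psi_i(c) \, \theta_i
\end{eqnarray*}
is a holomorphic section of $\pi$ near $\Supp(c)$, within $\epsilon$ of
$\tau$. Define a continuous section $\sigma_X$ of $P^{[n]}$ over
$\Om^{[n]}$ by
\begin{eqnarray} \label{sigma_X}
\sigma_X(\xi) = s_{\theta_c}|_\xi
= \sum_i \psi_i(c) \, s_{\theta_i}|_\xi,
\qquad \text{where } c = q_*[\xi].
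\end{eqnarray}
Its pullback under any holomorphic map from a manifold is smooth. By
(\ref{s_theta}), the difference between $\widehat \sigma_X$ and $s_\tau$
lies in $q^*F$ and has norm less than $\epsilon$.

\begin{lemma} \label{cut_Xn}
All the zeros of $\sigma_X$ lie in $\Om^{[n]}_\circ$, and there
$\sigma_X$ cuts out $\Xn$. The zero over $\xi' \in \Xn$ is
$\theta_{[\xi']}(\xi')$.
\end{lemma}
\begin{proof}
Let $c = q_*[\xi]$. We have $\sigma_X(\xi) = 0$ if and only if $\xi$ is
a subscheme of the image of $\theta_c$. In this case $q|_\xi$ is an
embedding, the subscheme $\xi' = q(\xi)$ has cycle $c$, and
$\xi = \theta_{[\xi']}(\xi')$. Conversely, this formula gives a zero for
every $\xi'$.

On a fiber of $q^{[n]}$ the cycle $c$ is constant, so $\sigma_X$ is
induced there by the single holomorphic section $s_{\theta_c}$. Its
derivative along the fiber at a zero $\xi$ is the map
$H^0(\xi, T_q|_\xi) \to H^0(\xi, P|_\xi)$ induced by $ds_{\theta_c}$.
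This is a complex linear isomorphism, since $ds_{\theta_c}: T_q \to P$
is an isomorphism of holomorphic bundles on the image of $\theta_c$.
\end{proof}

\subsection{\bf Proof of Theorem~\ref{thm_bord}}
\label{subsect_bord}
\par $\,$

Apply the above constructions to $X$ and $X'$ with the same large $N$,
and mark the objects attached to $X'$ by a prime. Embed $W$ in
$\C^N \times [0,1]$ with boundary
$\tau(X) \times \{0\} \sqcup \tau'(X') \times \{1\}$, as a product near
the two ends. The derivatives of $s_\tau$ and $s_{\tau'}$ identify the
normal bundles of the ends with $P$ and $P'$, and these identifications
represent the stably complex structures of $X$ and $X'$. Since $N$ is
large, the stably complex structure of $W$ gives a complex structure on
its normal bundle $N_W$ which extends those at the ends.

On a neighborhood $U$ of $W$ we can now find
\begin{enumerate}
\item[$\bullet$] a retraction $w: U \to W$,
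\item[$\bullet$] a complex bundle $\widetilde P$ of rank $N-2$ which
extends $N_W$, and
\item[$\bullet$] a section $s$ of $\widetilde P$ whose zero set is $W$,
\end{enumerate}
which restrict to $(q, P, s_\tau)$ and $(q', P', s_{\tau'})$ at the two
ends. Indeed, take the product data near the ends, and extend $w$ and
$\widetilde P$ by means of a tubular neighborhood. Then patch local
sections which vanish on $W$ and have the identity of $N_W$ as normal
derivative. The resulting section has no other zeros after $U$ is
shrunk.

Fix a metric on $\widetilde P$ and a compact neighborhood $D \subset U$
of $W$. Let $\delta > 0$ be the minimum of $|s|$ on the frontier of $D$
in $\C^N \times [0,1]$. Put
\begin{eqnarray*}
S = \{ (\xi, t) \in (\C^N)^{[n]} \times [0,1] \, | \,
\Supp(\xi) \times \{t\} \subset D \}.
\end{eqnarray*}
This space is compact. Let $S^\circ \subset S$ be defined in the same
way by the interior of $D$; it is open in
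$(\C^N)^{[n]} \times [0,1]$. Let $S_0 \subset S$ be the locus where
$t \in \{0, 1\}$. The spectrum of $\cR = \mathcal O^{[n]}$ over $S$ maps
to $D$. Composing with $w$, we get a family $\cF$ of length $n$ in $W$
over $S$.

Choose $\epsilon$ so small that the zeros of $\sigma_X$ and
$\sigma_{X'}$ lie in $S^\circ$, and that $\widehat \sigma_X$ and
$\widehat \sigma_{X'}$ differ from $s$ by less than $\delta$ over $S_0$.
By Lemma~\ref{lifting}~(ii), the modules $P^{[n]}$ and $P'^{[n]}$ over
$S_0$ extend to a projective $\cR$-module $\cP$ such that
$\widehat \cP$ is the pullback of $\widetilde P$. Its fibers are free
modules, so it has complex rank $n(N-2)$. By Lemma~\ref{lifting}~(i),
the sections $\sigma_X$ and $\sigma_{X'}$ extend to a section $\sigma$
of $\cP$ with $|\widehat \sigma - s| < \delta$. If
$\sigma(\xi, t) = 0$, then $|s| < \delta$ at every point of
$\Supp(\xi) \times \{t\}$. Hence
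\begin{eqnarray} \label{compact}
\text{the zero set of $\sigma$ is a compact subset of $S^\circ$}.
\end{eqnarray}

Let $\mathcal H$ be a resolution of the closure of the locus of reduced
subschemes in $(\C^N)^{[n]}$, chosen to be an isomorphism over the
smooth locus. In particular, $\mathcal H \to (\C^N)^{[n]}$ is proper,
and is an isomorphism over $\Om^{[n]}_\circ$ and $\Om'^{[n]}_\circ$. The
preimage $\widetilde S \subset \mathcal H \times [0,1]$ of $S^\circ$ is
a stably complex manifold with boundary, of dimension $2nN + 1$. The
pullback of $\sigma$ to $\widetilde S$ has compact zero set by
(\ref{compact}). On the boundary it is smooth and transverse, and by
Lemma~\ref{cut_Xn} its zero set there consists of $\Xn$ and $\Xpn$ with
their usual stably complex structures.

Approximate this pullback, relative to the boundary, by a smooth
transverse section with compact zero set $\Wn$. Then $\Wn$ is a stably
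complex bordism between $\Xn$ and $\Xpn$, of dimension
$2nN + 1 - 2n(N-2) = 4n+1$. Pull $\cF$ back to $\Wn$. For
$\xi' \in \Xn$, the map $w = q$ sends the subscheme
$\theta_{[\xi']}(\xi')$ isomorphically onto $\xi'$. So the restriction
of $\cF$ to $\Xn$ is the universal family of $X$, and similarly for
$X'$. \qed

\subsection{\bf The incidence varieties}
\par $\,$

\begin{proposition} \label{prop_Q}
Let $W$ be as in Theorem~\ref{thm_bord}, and fix $m$ and $k$. There are
a compact space $S_Q$ carrying three families in $W$ of lengths $m+k$,
$1$ and $m$, and maps
\begin{eqnarray*}
Q_X \longrightarrow S_Q \longleftarrow Q_{X'}
\end{eqnarray*}
which pull these families back to the three universal families, such
that $[Q_X]$ and $[Q_{X'}]$ have the same image in $H_*(S_Q; \Z)$.
\end{proposition}
\begin{proof}
Put $n = m+k$ and keep the notation of Subsection~\ref{subsect_bord}.
The variety $Q_{\C^N}$ is irreducible and proper over $(\C^N)^{[n]}$.
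Let $S_Q$ and $S_Q^\circ$ be the preimages of $S$ and $S^\circ$ in
$Q_{\C^N} \times [0,1]$. The three subschemes in a point of $Q_{\C^N}$,
together with $w$, define the three families.

By (\ref{compact}), the pullback under $\sigma$ of the Thom class of
$\cP$ has compact support in $S_Q^\circ$. Cap it with the Borel--Moore
fundamental class of $S_Q^\circ$. We get a class in the homology of
$S_Q^\circ$ relative to the two ends, whose boundary is the difference
of the corresponding cap products at $t = 1$ and $t = 0$. So these two
cap products have the same image in $H_*(S_Q; \Z)$.

The one at $t = 0$ can be computed over $\Om^{[n]}_\circ$, by
Lemma~\ref{cut_Xn}. For $\xi \in \Om^{[n]}_\circ$, the map $q$
identifies the points and subschemes of $\xi$ with those of $q(\xi)$.
Moreover, closures commute with base change along the submersion
$q^{[n]}$. Hence the part of $Q_{\C^N}$ over $\Om^{[n]}_\circ$ is
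$\Om^{[n]}_\circ \times_{\Xn} Q_X$. On each fiber of $q^{[n]}$, the
section $\sigma_X$ has a single zero, which is transverse and positive.
So its zero set in this fiber product is a copy of $Q_X$, and the cap
product is $[Q_X]$. The families restrict to the universal ones on this
copy as before. The same applies at $t = 1$.
\end{proof}

\section{\bf Split bordisms}
\label{sect_split}

From now on, $\La$ denotes $\Z$ or $\Z[1/2]$, and
$MU_\La$, $K_\La$ denote the corresponding localizations. A
{\it theory over $\La$} is a complex oriented theory whose coefficient
ring is a $\La$-algebra. The total Chern class $\sum_i c_i t^i$ extends
uniquely to a homomorphism on $K_\La^0$ with values in any theory over
$\La$, because power series with constant term $1$ have unique square
roots with constant term $1$ when $2$ is invertible.

\begin{definition}
A stably complex bordism $B$ between closed manifolds $M$ and $M'$ of
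even dimension $d$ is {\it $\La$-split} if $\Delta_M$ extends to
$MU_\La^d(B \times M)$ and $\Delta_{M'}$ extends to
$MU_\La^d(B \times M')$.
\end{definition}

\begin{lemma} \label{same_kernel}
Let $B$ be $\La$-split, and let $E$ be a theory over $\La$. The
restrictions
\begin{eqnarray*}
E^*(M \times Y) \longleftarrow E^*(B \times Y)
\longrightarrow E^*(M' \times Y)
\end{eqnarray*}
are surjective and have the same kernel. The resulting ring isomorphisms
$\Phi: E^*(M \times Y) \to E^*(M' \times Y)$ commute with integration
and with all operations between theories over $\La$. In $K_\La$, they
send $[TM]$ to $[TM']$.
\end{lemma}
\begin{proof}
The fundamental classes of $M$ and $M'$ have the same image in $E_d(B)$.
So for every finite complex $Y'$ we have
\begin{eqnarray} \label{stokes}
\int_M b = \int_{M'} b, \qquad b \in E^*(B \times Y').
\end{eqnarray}
Let $\kappa \in E^d(B \times M)$ extend $\Delta_M$. For
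$a \in E^*(M \times Y)$, integrating $\kappa \cdot a$ over the second
factor gives a class on $B \times Y$ which restricts to $a$. Next, let
$b \in E^*(B \times Y)$, and apply (\ref{stokes}) to $\kappa \cdot b$
with $Y' = M \times Y$. The left-hand side is $b|_{M \times Y}$, and the
right-hand side vanishes if $b|_{M' \times Y} = 0$. By symmetry, both
restrictions are onto and their kernels coincide.

Thus $\Phi$ is defined by $\Phi(b|_{M \times Y}) = b|_{M' \times Y}$. It
commutes with operations since these commute with restriction, and with
integration by (\ref{stokes}). The stable tangent bundle of $B$
restricts to those of $M$ and $M'$.
\end{proof}

We say that a bordism $W$ between surfaces $X$ and $X'$ has the
{\it extension property over $\La$} if, for every $Y$, the restrictions
from $K_\La^0(W \times Y)$ to $K_\La^0(X \times Y)$ and to
$K_\La^0(X' \times Y)$ are both surjective.

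\begin{proposition} \label{prop_split}
If $W$ has the extension property over $\La$, then the bordism $\Wn$ is
$\La$-split for every $n \ge 1$.
\end{proposition}
\begin{proof}
Put $M = \Xn$ and $B = \Wn$, and let $\cF$ be the family over $B$.
Extend $\gamma_n$ to a class
$\widetilde \gamma_n \in K_\La^0(W \times M)$. Using (\ref{taut}),
define
\begin{eqnarray*}
g = c_{2n} \big ( \widetilde \gamma_n^{\, \cF} - \chi_n \big )
\,\, \in \,\, MU_\La^{4n}(B \times M).
\end{eqnarray*}
By the naturality of (\ref{taut}) and Theorem~\ref{GT}, the image of
$g|_{M \times M}$ in ordinary cohomology is $\Delta_M$.

By Atiyah duality and the Thom isomorphism, classes in
$MU_\La^{4n}(B \times M)$ correspond to homotopy classes of
$MU_\La$-module maps
\begin{eqnarray*}
MU_\La \wedge B_+ \longrightarrow MU_\La \wedge M_+.
\end{eqnarray*}
The same holds with $M$ in place of $B$, and then $\Delta_M$ corresponds
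to the identity. Let $i: M \to B$ be the inclusion, and let $C$ be the
cofiber of the endomorphism $g \circ i$. We have just seen that
$g \circ i$ becomes the identity after base change to the
Eilenberg--Mac Lane spectrum $H\La$. So
$H\La \wedge_{MU_\La} C = 0$. But $C$ is bounded below, and this base
change preserves the lowest nonzero homotopy group. Hence $C = 0$.
Therefore $g \circ i$ is invertible, and $(g \circ i)^{-1} \circ g$ is
an extension of $\Delta_M$. The other end is treated in the same way.
\end{proof}

In the situation of Proposition~\ref{prop_split}, let $\Phi_n$ be the
isomorphisms attached to $\Wn$ by Lemma~\ref{same_kernel}, and let
$\Phi_0$ be the identity. A family of length one over $W^{[1]}$ is
simply a map $W^{[1]} \to W$, and ours is the identity on the boundary.
Thus
\begin{eqnarray} \label{Phi_1}
\Phi_1(b|_X) = b|_{X'} \qquad \text{for all } b \in E^*(W).
\end{eqnarray}

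\begin{proposition} \label{prop_Phi}
If $W$ has the extension property over $\La$, then the isomorphisms
$\Phi_n$ satisfy {\rm (i)--(iii)} of Theorem~\ref{thm_main} for theories
over $\La$.
\end{proposition}
\begin{proof}
Part (i) and the assertion about tangent bundles are contained in
Lemma~\ref{same_kernel}. If $\widetilde v \in K_\La^0(W)$ extends $v$,
then the class $\widetilde v^{\, \cF}$ on $\Wn$ restricts to $v^{[n]}$
and, by (\ref{Phi_1}), to $\Phi_1(v)^{[n]}$. This proves (ii).

For (iii), we use ordinary cohomology with coefficients in a
$\La$-algebra. Let $\cF$ be any family of length $n$ in $W$, over a
space $S$. For $a \in H^*(\Xn \times Y)$, put
\begin{eqnarray*}
a^\cF = \int_{\Xn}
c_{2n} \big ( \widetilde \gamma_n^{\, \cF} - \chi_n \big ) \cdot a
\,\, \in \,\, H^*(S \times Y).
\end{eqnarray*}
This is natural in $S$. For the universal family of $X$ it equals $a$,
by Theorem~\ref{GT}. Taking $S = \Wn$, we deduce that for the universal
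family of $X'$ it equals $\Phi_n(a)$. Apply this construction to the
three families of Proposition~\ref{prop_Q}, and take the slant product
with the common image of $[Q_X]$ and $[Q_{X'}]$. We obtain
\begin{eqnarray} \label{int_Q}
\int_{Q_X} b \cdot \alpha \cdot a
= \int_{Q_{X'}} \Phi_{m+k}(b) \cdot \Phi_1(\alpha) \cdot \Phi_m(a)
\end{eqnarray}
in $H^*(Y)$, for all $b \in H^*(X^{[m+k]} \times Y)$,
$\alpha \in H^*(X)$ and $a \in H^*(X^{[m]} \times Y)$.

Now let $a \in H^*(X^{[m]})$. By (\ref{def_a}) and (i), equation
(\ref{int_Q}) says that the class
\begin{eqnarray*}
\Phi_{m+k} \big ( \mathfrak a_{-k}(\alpha)(a) \big )
- \mathfrak a_{-k}(\Phi_1(\alpha)) \big ( \Phi_m(a) \big )
\end{eqnarray*}
has integral zero over $X'^{[m+k]}$ against $\Phi_{m+k}(b)$. Take
$Y = X'^{[m+k]}$, and choose $b$ so that $\Phi_{m+k}(b)$ is the class of
the diagonal. Then the displayed class itself is zero. Exchanging the
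roles of $a$ and $b$ gives the statement for $\mathfrak a_k(\alpha)$.
\end{proof}

\section{\bf Integral cohomology rings of Hilbert schemes}
\label{sect_ring}

In this section, homology has integer coefficients, and $T$ is as in
(\ref{def_T}).

\subsection{\bf Bordisms with the extension property}

\begin{proposition} \label{prop_ext}
Let $u: X \to T$ and $u': X' \to T$ satisfy $[X, u] = [X', u']$ in
$MU_4(T)$. Assume that $u_{2*}: H_2(X) \to G_2$ is bijective, that
$u_{1*}: H_1(X) \to G_1$ is surjective and becomes bijective after
tensoring with $\La$, and that the same holds for $u'$. Then $(X, u)$
and $(X', u')$ are joined by a bordism over $T$ which has the extension
property over $\La$.
\end{proposition}
\begin{proof}
Start with any stably complex bordism $W \to T$. We can make $W$
connected by connected sums. The kernel of $H_1(W) \to G_1$ is generated
by finitely many disjoint circles in the interior, and these are
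null-homotopic in $T$. Since $BU$ is simply connected, surgeries on
these circles can be performed so as to preserve the stably complex
structure and the map to $T$ (cf. \cite{Kre}). So we may assume that
$H_1(W) \to G_1$ is bijective.

Then $H_1(W, X') = 0$. By the duality
$H_k(W, X) \cong H^{5-k}(W, X'; \Z)$, the groups $H_5(W, X)$ and
$H_4(W, X)$ vanish, and $H_3(W, X)$ is free. Hence the map
$H_k(X) \to H_k(W)$ is
\begin{enumerate}
\item[$\bullet$] bijective for $k = 0$ and $k \ge 4$;
\item[$\bullet$] bijective after tensoring with $\La$ for $k = 1$;
\item[$\bullet$] split injective for $k = 2$, because $u_2$ extends to
$W$;
\item[$\bullet$] injective with free cokernel for $k = 3$.
\end{enumerate}

Consider the Atiyah--Hirzebruch spectral sequences for the $K$-homology
of $X$ and $W$. The only possible differential is $H_4 \to H_1$. It
vanishes in both cases, since $H_4$ is generated by $[X]$ and $X$ is
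$K$-oriented. So for both spaces, and compatibly with the inclusion, we
have
\begin{eqnarray*}
K_0 = H_0 \oplus H_2 \oplus \Z \cdot [X], \qquad
0 \to H_1 \to K_1 \to H_3 \to 0.
\end{eqnarray*}
It follows that $K_0(X) \to K_0(W)$ is split injective. After tensoring
with $\La$, the map $K_1(X) \to K_1(W)$ is injective with free cokernel,
hence also split.

Every graded module over $\pi_*(K_\La)$ has projective dimension at most
one. By the universal coefficient theorem (Chapter~IV of \cite{EKMM}),
every homomorphism between the homotopy groups of two $K_\La$-modules is
therefore induced by a module map. So
$K_\La \wedge X_+ \to K_\La \wedge W_+$ has a left inverse as a map of
$K_\La$-modules. Since $K_\La^0(X \times Y)$ is the group of module maps
from $K_\La \wedge X_+ \wedge Y_+$ to $K_\La$, each of its elements
extends to $W \times Y$. The same argument applies to $X'$.
\end{proof}

\subsection{\bf Cohomology systems}
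\label{subsect_sys}
\par $\,$

Write $G_1$ and $G_2$ as sums of cyclic groups of infinite or prime
power order. A homotopy class $u: X \to T$ is then a list of cohomology
classes with cyclic coefficients. If $\phi$ is an isomorphism between
the cohomology systems of $X$ and $X'$, then applying $\phi$ to this
list defines $\phi(u): X' \to T$.

Call a set of classes $e_j \in H^{d_j}(T; \Z/k_j)$ with $d_j \le 4$ a
{\it basis} of $T$ if evaluation gives isomorphisms
$H_d(T) \to \bigoplus_{d_j = d} \Z/k_j$ for all $d \le 4$. We allow
$k_j = 0$. By the universal coefficient theorem, every class of degree
at most $4$ with cyclic coefficients is then a sum of images of the
$e_j$ and the $\beta e_j$ under coefficient homomorphisms.

Let $x$ and $y$ denote fundamental classes of degrees $1$ and $2$. The
factors of $T$ have the following bases:
\begin{eqnarray*}
\begin{array}{llll}
K(\Z, 1): & 1, \, x; \qquad & K(\Z/k, 1): & 1, \, x, \, x \cdot \beta x;\\
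K(\Z, 2): & 1, \, y, \, y^2; \qquad & K(\Z/k, 2): & 1, \, y, \,
\mathfrak P(y).
\end{array}
\end{eqnarray*}
Here $\mathfrak P(y)$ is the square for $k$ odd and the Pontryagin
square for $k$ even (see \cite{Whi}). A basis of a product is obtained
from bases of the two factors as follows. Let $e$ and $f$ be members of
these bases with coefficients $\Z/k$ and $\Z/l$. If $k$ and $l$ are
coprime, the pair contributes nothing. If $k$ divides $l$, it
contributes the classes
\begin{eqnarray} \label{product}
e \times f \quad \text{and, when } l \ne 0, \quad e \times \beta f
\end{eqnarray}
modulo $k$. The case where $l$ divides $k$ is symmetric, and either
choice may be made when $k = l$. Indeed, in our range of degrees the
chain complexes of the factors are quasi-isomorphic to sums of shifted
cyclic groups, and for $k$ dividing $l \ne 0$ the complex
$\Z/k \otimes (\Z \stackrel{l}{\to} \Z)$ has zero differential.

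\begin{lemma} \label{lem_sys}
Let $\phi$ be an isomorphism between the cohomology systems of $X$ and
$X'$, and let $u$ be a marking of $X$. Then $u' = \phi(u)$ is a marking
of $X'$. Moreover, $\phi(u^*c) = u'^*c$ for all
$c \in H^d(T; \Z/m)$ with $d \le 4$ and $m \ge 0$.
\end{lemma}
\begin{proof}
A map $u$ is a marking exactly when the homomorphisms
\begin{eqnarray*}
\Hom(G_1, \Z/m) &\to& H^1(X; \Z/m), \\
\Hom(G_2, \Z/m) &\to& H^2(X; \Z/m)/\Ext(H_1(X), \Z/m)
\end{eqnarray*}
defined by $u_1$ and $u_2$ are bijective for all $m \ge 0$. The subgroup
$\Ext(H_1(X), \Z/m)$ is the reduction of the torsion subgroup of
$H^2(X; \Z)$. So this condition is preserved by $\phi$. By the above
description of a basis, every class $c$ is obtained from the fundamental
classes by operations which belong to the cohomology system. This gives
the second assertion.
\end{proof}

\subsection{\bf The bordism class of a marked surface}
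\par $\,$

We identify the reduced bordism group $\widetilde{MU}_2(T)$ with
$H_2(T) = \bigwedge^2 G_1 \oplus G_2$.

\begin{proposition} \label{prop_MU}
Let $u: X \to T$ and $u': X' \to T$ be markings such that
\begin{eqnarray} \label{primary}
u_*[X] = u'_*[X'], \quad
u_*(K_X \cap [X]) = u'_*(K_{X'} \cap [X']), \quad K_X^2 = K_{X'}^2.
\end{eqnarray}
Then $[X, u] - [X', u'] = [\Pee^1] \cdot a$ for some
$a \in \bigwedge^2 G_1$ with $2a = 0$. If $G_1 \otimes \Z_{(2)}$ is a
direct sum of isomorphic cyclic modules, then $[X, u] = [X', u']$.
\end{proposition}
\begin{proof}
Let $\Theta = [X, u] - [X', u']$. The two surfaces have the same Betti
numbers, hence by (\ref{primary}) the same Chern numbers. So $\Theta$
lies in $\widetilde{MU}_4(T)$, and its image in $H_4(T)$ is zero. By the
Atiyah--Hirzebruch spectral sequence, $\Theta = [\Pee^1] \cdot a$ for
some $a \in H_2(T)$. The homomorphism
$[M, f] \mapsto f_*(c_1(M) \cap [M])$ sends $[\Pee^1] \cdot a$ to $2a$
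and $\Theta$ to $0$. Thus $2a = 0$.

Next, we show that $[\Pee^1]$ annihilates every element of order two in
$G_2$. By naturality, it suffices to treat the generator of
$H_2(K(\Z/2, 2))$. This is the image of the generator
$h \in H_2(\Pee^\infty)$ under reduction modulo $2$. The group
$\widetilde{MU}_4(\Pee^\infty)$ is free of rank two, and its elements
are determined by the characteristic numbers $(L^2, L \cdot c_1)$, where
$L$ is the hyperplane class. These numbers are $(0, 2)$ for
$[\Pee^1] \cdot h$, so
\begin{eqnarray*}
3 \, [\Pee^1] \cdot h
= [\Pee^2, \mathcal O(1)] - [\Pee^2, \mathcal O(-1)].
\end{eqnarray*}
The right-hand side maps to zero in $MU_4(K(\Z/2, 2))$, and so does
$[\Pee^1] \cdot 2h$. Hence $[\Pee^1] \cdot h$ maps to zero. We may
therefore drop the component of $a$ in $G_2$, which proves the first
assertion.

If $G_1 \otimes \Z_{(2)}$ is free, then $\bigwedge^2 G_1$ has no
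$2$-torsion and $a = 0$. It remains to consider the case where $G_1$ is
finite with Sylow $2$-subgroup $(\Z/m)^r$. Then $a$ is a sum of elements
$(m/2) \, e \wedge f$ with $me = mf = 0$. The space $K(\Z/m, 1)$ is the
circle bundle over $\Pee^\infty$ whose Euler class in cobordism is
\begin{eqnarray*}
mL - \binom{m}{2} [\Pee^1] \, L^2 + \cdots.
\end{eqnarray*}
Its Gysin sequence gives classes $b_i \in MU_i(K(\Z/m, 1))$, $i = 1, 3$,
where $b_1$ maps to a generator of $H_1$, with the well-known relations
\begin{eqnarray*}
m b_1 = 0, \qquad m b_3 = \binom{m}{2} [\Pee^1] \cdot b_1.
\end{eqnarray*}
So $\binom{m}{2} [\Pee^1] \cdot (b_1 \times b_1) = m b_1 \times b_3 = 0$.
Since $m - 1$ is a unit modulo $m$, we get
$(m/2) [\Pee^1] \cdot (b_1 \times b_1) = 0$. Pushing forward along
$(e, f): (\Z/m)^2 \to G_1$ shows that $[\Pee^1]$ annihilates
$(m/2) \, e \wedge f$. Hence $\Theta = 0$.
\end{proof}

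\subsection{\bf Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm_split}]
Assume (a). By Proposition~\ref{prop_ext}, there is a bordism with the
extension property over $\Z$. Proposition~\ref{prop_split} gives (c),
and Proposition~\ref{prop_Phi} gives the isomorphisms $\Phi_n$. Clearly
(c) implies (b).

Finally, let $B$ be a split bordism between $X$ and $X'$, and let $u$ be
a marking of $X$. By Lemma~\ref{same_kernel}, $B$ induces an isomorphism
$\Phi$ of cohomology systems, and $u$ extends to a map $B \to T$ whose
restriction to $X'$ is $\Phi(u)$. This restriction is a marking by
Lemma~\ref{lem_sys}. So (b) implies (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Choose a marking $u$ of $X$, and put $u' = \phi(u)$. By
Lemma~\ref{lem_sys}, $u'$ is a marking. Since $\phi$ preserves the point
class and the canonical class, evaluation on a basis of $T$ shows that
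(\ref{primary}) holds.

Under the assumption on $H_1(X)$, Proposition~\ref{prop_MU} gives
$[X, u] = [X', u']$, and we put $\La = \Z$. In general, we put
$\La = \Z[1/2]$ and replace $G_1$ by its quotient by the $2$-primary
torsion subgroup. This kills the element $a$ of
Proposition~\ref{prop_MU}, so again $[X, u] = [X', u']$. In both cases,
Propositions~\ref{prop_ext}, \ref{prop_split} and \ref{prop_Phi} provide
isomorphisms $\Phi_n$ satisfying (i)--(iii) for all theories over $\La$.

It remains to compare $\Phi_1$ with $\phi$. Let $\Z/m$ be a finite
quotient of $\La$. Every class in $H^d(X; \Z/m)$ with $d \le 2$ has the
form $u^*c$. Both maps send it to $u'^*c$, by (\ref{Phi_1}) and
Lemma~\ref{lem_sys}. Both maps preserve the Poincar\'e pairing, which is
perfect, so they also agree in degrees $3$ and $4$. Finally, a class
with coefficients in $\La$ is determined by its reductions.
\end{proof}

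\subsection{\bf Surfaces with cyclic first homology}
\par $\,$

In the following case, the finite coefficients can be dispensed with.

\begin{corollary}
Assume that $H_1(X)$ and $H_1(X')$ are cyclic of odd order $m$. Let
$\psi: H^2(X; \Z) \to H^2(X'; \Z)$ be an isomorphism which preserves the
intersection form and the canonical class. Then
$E^*(\Xn) \cong E^*(\Xpn)$ as rings, for all $n$ and all complex
oriented theories $E$.
\end{corollary}
\begin{proof}
Let $x$ generate $H^1(X; \Z/m)$. Then $\beta x$ generates the torsion of
$H^2(X; \Z)$. Let $\ell_1, \ldots, \ell_r$ be a basis of a complement.
By Poincar\'e duality modulo $m$, there is a class $y \in H^2(X; \Z/m)$
with $y \cdot \beta x = 1$ and $y \cdot \ell_i = 0$ for all $i$. Since
$m$ is odd, we can arrange $y^2 = 0$ by adding a multiple of $\beta x$.
By duality again, $u = (x; \ell_1, \ldots, \ell_r, y)$ is a marking with
$G_1 = \Z/m$ and $G_2 = \Z^r \oplus \Z/m$. Define $u'$ in the same way,
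starting from $\beta x' = \psi(\beta x)$ and $\ell_i' = \psi(\ell_i)$.

The construction of a basis in Subsection~\ref{subsect_sys} applies to
these cyclic factors, since all the finite ones have the same order. By
(\ref{product}), $T$ has a basis whose members of degree $2$ are the
$\ell_i$ and $y$, and whose members of degree $4$ are
\begin{eqnarray*}
\ell_i \cdot \ell_j, \qquad \ell_i \cdot y, \qquad y^2, \qquad
\beta x \cdot y.
\end{eqnarray*}
The latter take the same values on $X$ and $X'$. So do the numbers
$K_X \cdot \ell_i$ and $K_X \cdot y$, the last being the coefficient of
$\beta x$ in $K_X$. Thus (\ref{primary}) holds, and the corollary
follows from Proposition~\ref{prop_MU} and Theorem~\ref{thm_split}.
\end{proof}

\end{document}
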